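\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{nonum-theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bO}{\mathscr O}
\newcommand{\bS}{\mathscr S}
\newcommand{\ovR}{\overline R}
\newcommand{\ovC}{\overline C}
\newcommand{\WCor}{\mathrm{WCor}}
\newcommand{\GWCor}{\mathrm{GWCor}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\coker}{coker}

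\begin{document}

\title{Singular homology of real algebraic varieties\\ via Witt-correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue, with integer coefficients, of the Suslin--Voevodsky theorem on singular homology. Let $X$ be a separated scheme of finite type over a real closed field $R$. The homology of the complex of Witt-correspondences from algebraic simplices to $X$ is
$H_*(X(R);\Z)\oplus H_*(X(\ovR)/\sigma,X(R);\Z/2)$, where $\sigma$ is conjugation. More generally, the algebraic and semialgebraic singular complexes of any presheaf with Witt-transfers are quasi-isomorphic. The proof rests on a rigidity theorem for real closed valuation rings.
\end{abstract}

\section{Introduction}

Rigidity theorems go back to Suslin \cite{Su}. He showed that K-theory with finite coefficients prime to the characteristic is unchanged by extensions of algebraically closed fields. Gabber \cite{Ga} and Gillet and Thomason \cite{GT} treated henselian rings. Suslin and Voevodsky \cite{SV} proved rigidity for torsion homotopy invariant presheaves with transfers. They used it to show that the complex $\mathrm{Cor}(\Delta^\bullet,X)\otimes\Z/n$ computes the singular homology $H_*(X(\mathbb C);\Z/n)$ of a complex variety. Finite coefficients are necessary here, since the zeroth homology of $\mathrm{Cor}(\Delta^\bullet,\mathbb G_m)$ is $\Z\oplus\mathbb C^*$.

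Rigidity was later proved for weaker transfers \cite{PY,HY}. Further comparisons with topology are due to Friedlander and Walker \cite{FW1,FW2}, Levine \cite{Le}, and Heller and Ormsby \cite{HO}. The last paper identifies Suslin homology with finite coefficients over a real closed subfield of $\mathbb R$ with Bredon homology.

Rigidity with no torsion hypothesis was found by Bachmann \cite{Ba} for $\rho$-periodic theories and by Druzhinin \cite{Dr} for presheaves with Witt-transfers. Ananyevskiy and Druzhinin \cite{AD} gave a common generalisation. These results raise the question whether there is also a Suslin--Voevodsky theorem with integer coefficients. We prove that there is.

Let $R$ be a real closed field, let $\ovR=R[i]$, and let $\sigma$ be conjugation. Put
$$H^W_n(X)=H_n(\WCor(\Delta^\bullet_R,X)).$$
These groups, built from Witt groups of sheaves on $\Delta^n\times X$ with support finite over $\Delta^n$, are the analogue of Suslin homology for Druzhinin's Witt-motives \cite{Dr2}. For a semialgebraic set, $H_*$ denotes semialgebraic singular homology, which is ordinary singular homology if $R=\mathbb R$.

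\begin{nonum-theorem}
For every separated scheme $X$ of finite type over $R$ and every $n$ there is an isomorphism, natural in $X$,
$$H^W_n(X)\simeq H_n(X(R);\Z)\oplus H_n(X(\ovR)/\sigma,\,X(R);\,\Z/2).$$
\end{nonum-theorem}

So these groups are finitely generated, they vanish for $n>2\dim X$, and they contain the integral homology of the real locus as a direct summand. The scheme $X$ may be singular and non-proper, and $R$ may be non-archimedean.

The integral topology of $X(R)$ has been reached algebraically before by passing to large weights. One uses high powers of the fundamental ideal \cite{Ja,HWXZ}, or one inverts $\rho$ \cite{Ba,ABEH}. Both operations discard the non-real points. For smooth $X$ and with $2$ inverted, our formula is what \cite{Ba} leads one to expect. The theorem above is in weight zero, with nothing inverted or completed.

We deduce it from a statement about all presheaves. Write $|\Delta^n|$ for the standard semialgebraic simplex and $\bS(T)$ for the ring of continuous semialgebraic functions $T\to R$.

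\begin{nonum-theorem}
For every presheaf $F$ with Witt-transfers the restriction map
$$F(R[\Delta^\bullet])\to F(\bS(|\Delta^\bullet|))$$
is a quasi-isomorphism. For a presheaf with Grothendieck--Witt transfers, its cone has uniquely divisible homology.
\end{nonum-theorem}

This in turn follows from a rigidity theorem, which combines henselian rigidity with invariance under extensions of real closed fields.

\begin{nonum-theorem}
Let $V\supset R$ be a valuation ring whose fraction field and residue field are real closed. Then $F(R)\simeq F(V)$ for every homotopy invariant presheaf $F$ with Witt-transfers.
\end{nonum-theorem}

Several ingredients are borrowed. The general plan and the use of relative Picard groups are those of \cite{SV}. The homotopy given by a pencil of divisors is taken from \cite{Dr,AD}. The bisimplicial comparison of two singular complexes, and its combination with a local criterion for acyclicity, are due to Friedlander and Walker \cite{FW1,FW2,FW3}; see also Aoki \cite{Ao}. For valuation rings as points of a site see \cite{GK}. The method needs a real closed base, and we do not compute $H^W_*$ over general fields.

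Section 2 recalls Witt-correspondences and computes them over real closed valuation rings. Section 3 proves the rigidity theorem, and Section 4 the comparison theorems. The Appendix recalls two standard arguments, on Picard groups and on descent.

\section{Witt-correspondences}

Throughout, algebras are commutative $R$-algebras and $X$ is a separated scheme of finite type over $R$. We write $A[i]=A\otimes_R\ovR$ and $A[\Delta^n]=A[t_0,\dots,t_n]/(\sum t_j-1)$.

\begin{definition}
Let $\mathcal P(A,X)$ be the exact category of finitely presented sheaves on $X_A$ that are flat over $A$ and have support finite over $A$. An object is thus a module $M$ over $\bO(Z)$, for some closed $Z\subset X_A$ finite and finitely presented over $A$, such that $M$ is finitely generated projective over $A$. The duality is $M^*=\Hom_A(M,A)$. A \emph{quadratic space} is an object with a non-degenerate symmetric $A$-bilinear form for which $\bO(Z)$ acts by self-adjoint operators.

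The group $\GWCor(A,X)$ is generated by isometry classes of quadratic spaces. The relations are $[P\perp Q]=[P]+[Q]$, and $[P]=[H(L)]$ whenever $L$ is a Lagrangian of $P$. Here $H(L)=L\oplus L^*$ is the hyperbolic space. The classes $[H(L)]$ generate a subgroup $\Hyp$, and
$$\WCor(A,X)=\GWCor(A,X)/\Hyp .$$
\end{definition}

For smooth affine schemes $\WCor$ is the group of \cite{Dr}. Both groups are functorial in $A$ and $X$. By finite presentation they commute with filtered colimits in $A$.

Subobjects are always assumed to have their quotient in $\mathcal P(A,X)$. We use two standard facts \cite[\S2]{Sch}. The class $[H(L)]$ is additive in exact sequences, and for an isotropic subobject $L\subset P$
\begin{equation}\label{eq-red}
[P]=[L^\perp/L]+[H(L)].
\end{equation}

Tensor product defines compositions
$$\GWCor(A,\Spec B)\times\GWCor(B,X)\to\GWCor(A,X),$$
and likewise for $\WCor$. The proof in \cite[Proposition 1]{Dr} does not use smoothness; see also \cite[\S2]{Dr2}.

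\begin{definition}
A \emph{presheaf with Witt-transfers} (respectively \emph{GW-transfers}) is an additive presheaf on the category of affine $R$-schemes of finite type with morphisms $\WCor$ (respectively $\GWCor$). We regard it as a functor of algebras and extend it to all algebras by filtered colimits. It is \emph{homotopy invariant} if $F(A)\simeq F(A[t])$ for all $A$. Finally,
$$\overline{\GWCor}(A,X)=\coker\bigl(\GWCor(A[t],X)\xrightarrow{\;ev_0-ev_1\;}\GWCor(A,X)\bigr).$$
\end{definition}

A presheaf given only on smooth affine schemes, as in \cite{Dr}, extends to all affine schemes of finite type by additive left Kan extension. This does not change its values on smooth schemes.

We need two kinds of classes. A point $x\in X(A)$ gives an object $A_x$ of rank one. We write $\langle u\rangle_x$ for $A_x$ with the form given by $u\in A^*$, and $[x]$ for the class of $\langle1\rangle_x$. A point $z\in X(A[i])$ gives an object $A[i]_z$ of rank two. We write $\tau(z)$ for its class with the form $(v,w)\mapsto\mathrm{Re}(vw)$. Conjugation preserves this form, multiplication by $i$ changes its sign, and in the basis $1,i$ it is $\langle1,-1\rangle$. Hence
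\begin{equation}\label{eq-tau}
\tau(\sigma z)=\tau(z),\qquad 2\tau(z)=[H(A[i]_z)],\qquad \tau(x)=[x]+[\langle-1\rangle_x]=[H(A_x)]
\end{equation}
for $z\in X(A[i])$ and $x\in X(A)$. So $x\mapsto[x]$ and $z\mapsto\tau(z)$ define natural maps
\begin{align*}
\Theta_A&\colon\ \Z[X(A)]\oplus\Z[X(A[i])/\sigma]\longrightarrow\GWCor(A,X),\\
\Theta^W_A&\colon\ \Z[X(A)]\oplus\frac{(\Z/2)[X(A[i])/\sigma]}{(\Z/2)[X(A)]}\longrightarrow\WCor(A,X).
\end{align*}

\begin{definition}
A \emph{real closed valuation ring} is a valuation ring $V\supset R$ whose fraction field $K$ and residue field are both real closed. The case $V=K$ is allowed.
\end{definition}

Such a ring has the following properties.
\begin{itemize}
\item For $c\in V$, either $c$ or $-c$ is a square in $V$.
\item The ring $V[i]$ is local and \'etale over $V$, so it is the integral closure of $V$ in the algebraically closed field $K[i]$. Hence $V[i]$ is a valuation ring and $V$ is henselian.
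\item By Hensel's lemma, a maximal subfield of $V$ containing $R$ maps isomorphically onto the residue field.
\item By resolution of singularities and the valuative criterion of properness, $V$ is a filtered union of smooth subalgebras.
\end{itemize}

\begin{proposition}\label{prop-val}
If $V$ is a real closed valuation ring, then $\Theta_V$ and $\Theta^W_V$ are isomorphisms.
\end{proposition}

\begin{proof}
Put $V'=V[i]$. If $M\in\mathcal P(V,X)$ and $N\subset M_K$ is a subobject, then its \emph{saturation} $N\cap M$ is a subobject of $M$, because finitely generated torsion-free $V$-modules are free. A simple subquotient of $M_K$ is $K$ or $K[i]$, with $\bO(Z)$ acting through a homomorphism to that field. As $\bO(Z)$ is integral over $V$, this homomorphism is a point of $X(V)$ or of $X(V')$.

\emph{1) $\Theta_V$ is injective.} A quadratic space over $K$ is the orthogonal sum of its parts supported at the closed points $\xi$ of $X_K$. The dimension and the signature of the $\xi$-part are homomorphisms $\GWCor(K,X)\to\Z$. The class $[x]$ has invariants $(1,1)$ at $x$, the class $\tau(z)$ has invariants $(2,0)$ at the point defined by $z$, and both have zero invariants elsewhere. Since $X$ is separated, $X(V')/\sigma$ injects into the set of closed points of $X_K$. So these classes are linearly independent.

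\emph{2) The group $K_0(\mathcal P(V,X))$ is generated by the objects $V_x$ and $V'_z$.} Saturating a composition series, we reduce to an object $M$ with $M_K$ simple. If $M$ has rank one, then $M\simeq V_x$.

Otherwise $M$ is a lattice in $K[i]$, and $\bO(Z)$ acts through some $z\colon\bO(Z)\to V'$. Dividing by an element of $M$ of least valuation, we may assume $1\in M\subset V'$. Then $M=V+c^2iV$ for some non-zero $c\in V$. Thus $M$ is a subring of $V'$, and it contains the image of $z$. Put $N=V+ciV$. The lattices $N$, $iN$ and $cV'$ are $M$-modules, hence objects of $\mathcal P(V,X)$. They satisfy
$$N+iN=V',\quad N\cap iN=cV',\qquad M+cV'=N,\quad M\cap cV'=cN.$$
In $K_0$ this gives $2[N]=2[V'_z]$ and $[M]+[V'_z]=2[N]$. Therefore $[M]=[V'_z]$.

By \eqref{eq-tau} it follows that $\Hyp$ is generated by the classes $\tau(x)$ for $x\in X(V)$ and $2\tau(z)$ for $z\in X(V')$.

\emph{3) $\Theta_V$ is surjective.} By step 2 we may work modulo $\Hyp$. Let $P$ be a quadratic space. By saturation and \eqref{eq-red}, we may assume that $P_K$ has no non-zero isotropic subobject. Then the form is non-degenerate on every simple subobject, so $P_K$ is an orthogonal sum of simple objects.

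A form on $K$ is isometric to $\langle\pm1\rangle$. A form on $K[i]$ for which $K[i]$ is self-adjoint is $\mathrm{Re}(cvw)$ with $c\in K[i]^*$, and $c$ is a square. Hence $P_K\simeq Q_K$, where $Q$ is an orthogonal sum of spaces $\langle\pm1\rangle_x$ and $(V'_z,\mathrm{Re}(vw))$. By \eqref{eq-tau}, $[Q]$ lies in the image of $\Theta_V$.

The saturation of the graph of the isometry $P_K\simeq Q_K$ is an isotropic subobject of half rank in $P\perp(-Q)$, that is, a Lagrangian. So $[P]\equiv[Q]$ modulo $\Hyp$.

Thus $\Theta_V$ is an isomorphism. The description of $\Hyp$ in step 2 gives the claim for $\Theta^W_V$.
\end{proof}

Next we recall how divisors on curves give quadratic spaces; compare \cite[Construction 1]{Dr}.

\begin{construction}\label{constr}
Let $B$ be a noetherian algebra, $C$ a smooth affine curve over $B$, and $g\colon C\to X$ a morphism. Let $Z\subset C$ be an effective Cartier divisor, finite and flat over $B$, and let $\mathcal N$ be a line bundle with $\mathcal N^{\otimes2}\simeq\omega_{C/B}(Z)$. By the adjunction formula, $\omega_{C/B}(Z)|_Z\simeq\Hom_B(\bO_Z,B)$ as $\bO_Z$-modules. The composite
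$$\mathcal N|_Z\times\mathcal N|_Z\to\Hom_B(\bO_Z,B)\xrightarrow{\ \text{value at }1\ }B$$
is therefore a non-degenerate symmetric form for which $\bO_Z$ is self-adjoint. Pushing forward along $g$, we get a quadratic space in $\mathcal P(B,X)$.
\end{construction}

\begin{lemma}\label{lm-red}
Suppose that $B$ is local and $Z=a+2nE$, where $a\in C(B)$ and $E$ is an effective Cartier divisor, finite and flat over $B$. Let $P$ be an invertible $\bO_Z$-module with a non-degenerate symmetric form for which $\bO_Z$ is self-adjoint. Then for some $u\in B^*$
$$[P]=[\langle u\rangle_{g(a)}]+n[H(\bO_E)]\quad\text{in }\GWCor(B,X).$$
\end{lemma}

\begin{proof}
Since $Z$ is semilocal, $P\simeq\bO_Z$. For an ideal $I$, the orthogonal of $IP$ is the annihilator of $I$ in $P$. So $L=\bO(-a-nE)P$ has orthogonal $L^\perp=\bO(-nE)P$. The quotient $L^\perp/L$ has rank one and is supported on $a$. The module $L\simeq\bO_{nE}$ has a filtration with $n$ quotients $\bO_E$. All these modules are flat over $B$, so \eqref{eq-red} gives the formula.
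\end{proof}

\section{Rigidity theorem}

Fix a smooth affine $R$-scheme $Y$. For $a,b\in Y(A)$ write $a\approx b$ if, for every $n\ge1$, the class $[a]-[b]$ lies in the image of $n\cdot\Hyp$ in $\overline{\GWCor}(A,Y)$. This is an equivalence relation, and it is preserved by homomorphisms $A\to A'$. It implies that $a$ and $b$ are homotopic as Witt-correspondences.

\begin{theorem}\label{th-rig}
Let $V$ be a real closed valuation ring and $f\in Y(V)$. Then $f\approx y$ for some $y\in Y(R)$.
\end{theorem}

\begin{corollary}\label{cor-rig}
Let $F$ be a homotopy invariant presheaf which either has Witt-transfers, or has GW-transfers and is killed by a positive integer. Then $F(R)\to F(V)$ is an isomorphism for every real closed valuation ring $V$.
\end{corollary}

\begin{proof}
Every element of $F(V)$ has the form $f^*\alpha$ with $Y$ smooth affine, $f\in Y(V)$ and $\alpha\in F(Y)$. Take $y$ as in the theorem. By the hypothesis on $F$, the class $[f]-[y]$ acts as zero. So $f^*\alpha$ is the image of $y^*\alpha\in F(R)$.

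If an element of $F(R)$ dies in $F(V)$, it dies in $F(Y)$ for some smooth affine $Y$ with a $V$-point. Then $Y$ has an $R$-point, so the element is zero.
\end{proof}

\noindent\emph{Idea of the proof of Theorem \ref{th-rig}.} If two real points of a curve lie on one arc, their difference lies in the identity component of the real points of the generalised Jacobian, so it is divisible. This gives a pencil joining $a+2nE$ to $b+2nE'$, and the doubled parts are hyperbolic. A sign remains, and it is fixed by the signature. We first move $f$ to its closed point along curves, and then move that point along a path to an $R$-point.

\begin{lemma}\label{lm-curve}
Let $B$ be a noetherian henselian local algebra with real closed residue field $\kappa$. Let $\ovC$ be a smooth projective curve over $B$ with geometrically connected fibres. Let $D\subset\ovC$ be closed and finite over $B$, with affine complement $C$. Suppose that $a,b\in C(B)$ satisfy:
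\begin{enumerate}
\item[(i)] their reductions lie in one semialgebraic component of $C(\kappa)$;
\item[(ii)] the bundle $\omega_{C/B}(a)$ is trivial on $C$.
\end{enumerate}
Then $g(a)\approx g(b)$ for every morphism $g\colon C\to Y$.
\end{lemma}

\begin{lemma}\label{lm-path}
Let $\kappa\supset R$ be a real closed field. If $a,b$ lie in one semialgebraic component of $Y(\kappa)$, then $a\approx b$.
\end{lemma}

\begin{lemma}\label{lm-hens}
Let $U$ be a smooth scheme over a real closed field $\kappa\supset R$, let $x\in U(\kappa)$, and let $g\colon U\to Y$ be a morphism over $R$. Then the point of $Y(\bO^h_{U,x})$ given by $g$ is equivalent under $\approx$ to the constant point $g(x)$.
\end{lemma}

Lemma \ref{lm-hens} is a form of the rigidity theorems of \cite{Dr,AD}. We include its short deduction from Lemma \ref{lm-curve}.

\begin{proof}[Proof of Lemma \ref{lm-curve}]
Fix $n$. By Proposition \ref{prop-pic} of the Appendix, $\bO(a-b)\simeq\mathcal M^{\otimes2n}$ as line bundles on $\ovC$ trivialised along $D$.

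Choose an ample bundle $\bO(1)$ and trivialise it on the semilocal scheme $D$. By Serre vanishing, for large $m$ the bundles $\bO(m)$ and $\mathcal M(m)$ have sections equal to $1$ on $D$. Let $E$ and $E'$ be their zero schemes. They are proper over $B$ and closed in the affine scheme $C$, hence finite. They are flat because the sections are non-zero on each fibre. We obtain an isomorphism
$$\bO(a+2nE)\simeq\bO(b+2nE')$$
under which the canonical sections $s_0,s_1$ of the two sides agree on $D$.

The section $(1-t)s_0+ts_1$ on $\ovC_{B[t]}$ has no zeros on $D_{B[t]}$. So its zero scheme $Z\subset C_{B[t]}$ is finite and flat over $B[t]$, for the same reasons. By (ii), on $C_{B[t]}$ we have $\omega(Z)\simeq\bO(nE)^{\otimes2}$. Construction \ref{constr} gives a quadratic space $P$ in $\mathcal P(B[t],Y)$. By Lemma \ref{lm-red}, its fibres at $t=0,1$ have classes
$$[P_0]=[\langle u\rangle_{g(a)}]+n[H(\bO_E)],\qquad [P_1]=[\langle v\rangle_{g(b)}]+n[H(\bO_{E'})]$$
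with $u,v\in B^*$. Multiplying the form by $u^{-1}$, we may assume $u=1$.

Modulo the maximal ideal of $B$, the form on $P$ is an invertible symmetric matrix over $\kappa[t]$. Its signature is a locally constant semialgebraic function of $t\in\kappa$, hence constant. So the residue of $v$ is positive, and $v$ is a square by Hensel's lemma. Therefore
$$[g(a)]-[g(b)]=n\bigl([H(\bO_{E'})]-[H(\bO_E)]\bigr)\quad\text{in }\overline{\GWCor}(B,Y).\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm-path}]
Join $a$ to $b$ by a continuous semialgebraic path $\gamma$. We are free to cut it into finitely many pieces and to discard constant pieces. So assume that $\gamma$ is injective, that it lies on an irreducible algebraic curve $\Gamma\subset Y_\kappa$, and that its interior avoids the singular points of $\Gamma$.

The normalisation $C\to\Gamma$ is finite, so the lift of the interior of $\gamma$ to $C(\kappa)$ is bounded and extends to the endpoints. We regard $\gamma$, $a$ and $b$ as lying on $C$. This curve is smooth and affine, and it is geometrically connected because it has a rational point.

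Cutting again and shrinking $C$, we may assume that there is an \'etale map $z\colon C\to\mathbb A^1_\kappa$. The semialgebraic function $z\circ\gamma$ is locally injective, hence strictly monotone. So we can remove from $C$ the zeros of $z-z(a)$ other than $a$ without touching $\gamma$. Now $dz/(z-z(a))$ generates $\omega_C(a)$, and Lemma \ref{lm-curve} applies with $B=\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm-hens}]
We use induction on $d=\dim_xU$. The case $d=0$ is trivial. For $d>0$, after shrinking $U$ around $x$ there is an elementary fibration $p\colon U\to U'$ with $U'$ smooth of dimension $d-1$. This is Artin's theorem \cite[XI.3.3]{SGA4}; for infinite base fields see \cite[Proposition 2.3]{PSV}. It means that $U$ is the complement of a divisor, finite \'etale and surjective over $U'$, in a smooth projective curve over $U'$ with geometrically connected fibres.

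Put $B=\bO^h_{U,x}$ and $B'=\bO^h_{U',p(x)}$. Since $p$ is smooth, it has a section $e\colon\Spec B'\to U$ through $x$. Base change along $\Spec B\to U'$ gives a curve $C=\ovC- D$ over $B$. It has the tautological section $a$ and a section $b$ induced by $e$. Both reduce to $x$.

The divisor $D$ is ample, so for large $m$ the bundle $\omega_{\ovC/B}(a+mD)$ has a section that does not vanish at $x$. Its zero scheme misses $a$ and $b$. It is finite over $B$, being proper with finite closed fibre. After adding it to $D$, conditions (i) and (ii) hold. Hence $g(a)\approx g(b)$.

Finally, $e$ factors through an \'etale neighbourhood of $p(x)$, which has dimension $d-1$. By induction $g\circ e\approx g(x)$ over $B'$. So $g(b)\approx g(x)$ over $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-rig}]
Choose a subfield $\kappa\subset V$ that contains $R$ and maps onto the residue field. Let $x\in Y(\kappa)$ be the reduction of $f$. Since $V$ is henselian, $f$ factors through a $\kappa$-homomorphism $\bO^h_{Y_\kappa,x}\to V$. So $f\approx x$ by Lemma \ref{lm-hens}.

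The semialgebraic components of $Y(\kappa)$ are the extensions of those of $Y(R)$ \cite[\S5.3]{BCR}. So the component of $x$ contains a point $y\in Y(R)$, and $x\approx y$ by Lemma \ref{lm-path}.
\end{proof}

\section{Comparison theorem}

Semialgebraic singular homology is defined using continuous semialgebraic maps from
$$|\Delta^n|=\{t\in R^{n+1}: t_j\ge0,\ \textstyle\sum t_j=1\}.$$
It satisfies the Eilenberg--Steenrod axioms, can be computed from triangulations, and agrees with ordinary homology over $\mathbb R$; see \cite{EW}.

The spaces $X(R)\subset X(\ovR)$ can be embedded as semialgebraic sets in some $R^N$. This is clear for quasi-projective $X$, and in general it follows from \cite{Ro}. The quotient $X(\ovR)/\sigma$ is the image of the map $z\mapsto(z+\sigma z,\,(z-\sigma z)^{\otimes2})$, and the projection to it is proper.

\begin{theorem}\label{th-comp}
Let $F$ be a presheaf with GW-transfers, and let
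$$c_F\colon F(R[\Delta^\bullet])\to F(\bS(|\Delta^\bullet|))$$
be the restriction map. Then the cone of $c_F$ has uniquely divisible homology. If $F$ has Witt-transfers, then $c_F$ is a quasi-isomorphism.
\end{theorem}

\begin{theorem}\label{th-main}
For every separated scheme $X$ of finite type over $R$ there are natural isomorphisms
$$H^W_n(X)\simeq H_n(X(R);\Z)\oplus H_n(X(\ovR)/\sigma,X(R);\Z/2).$$
There is also a natural long exact sequence
$$\dots\to Q_{n+1}\to H_n(\GWCor(\Delta^\bullet_R,X))\to H_n(X(R);\Z)\oplus H_n(X(\ovR)/\sigma;\Z)\to Q_n\to\cdots$$
in which the groups $Q_n$ are $\mathbb Q$-vector spaces.
\end{theorem}

\begin{corollary}\label{cor-main}
\leavevmode
\begin{enumerate}
\item[1)] The groups $H^W_n(X)$ are finitely generated and vanish for $n>2\dim X$.
\item[2)] If $X$ is a scheme over $\ovR$, then its groups $H_n^W$ formed over $\ovR$ are the homology groups, with coefficients $\Z/2$, of its set of rational points over $\ovR$.
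\item[3)] For $q\ge1$ the group $H^W_n(\mathbb G_m^{\wedge q})$ is $\Z$ for $n=0$, is $\Z/2$ for $1\le n\le q$, and is zero otherwise.
\end{enumerate}
\end{corollary}

Part 3 computes the Witt-motivic cohomology of $R$ in all positive weights.

\begin{proof}[Proof of Corollary \ref{cor-main}]
Part 1 follows from triangulation.

For part 2, regard $X$ as an $R$-scheme. The category $\mathcal P(A,X)$ equals the category $\mathcal P(A[i],X)$ formed over $\ovR$, and $\mathrm{Re}$ identifies the two dualities. The real locus is empty, and $\sigma$ exchanges two copies of the set of rational points over $\ovR$.

For part 3, the space $\mathbb G_m(\ovR)$ retracts equivariantly onto the unit circle. The $q$-th smash power of this circle is the one-point compactification of $R^q$ with $\sigma=-1$. Its fixed locus is $S^0$, which contributes $\Z$ in degree zero. The relative homology of the quotient is $H_{n-1}(\mathbb P^{q-1}(R);\Z/2)$.
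\end{proof}

\begin{remark}
The groups $Q_n$ do not vanish in general. The determinant of the action of the coordinate maps $H_0(\GWCor(\Delta^\bullet_R,\mathbb G_m))$ onto $R^*$, so this group is not finitely generated.
\end{remark}

\noindent\emph{Idea of the proofs.} Up to quasi-isomorphism, the semialgebraic singular complex of a functor sees only its values on real closed valuation rings. On these rings the homology presheaves of the algebraic singular complex are constant by Corollary \ref{cor-rig}, and $\WCor(-,X)$ is known by Proposition \ref{prop-val}.

\medskip
Let $\mathcal T$ be the category of closed bounded semialgebraic sets over $R$ and continuous semialgebraic maps. It has finite limits. We make it a site by taking finite jointly surjective families as covers. For an abelian presheaf $G$ on $\mathcal T$, let $\Sing G$ be the complex $G(|\Delta^\bullet|)$. The functor $\Sing$ is exact. We call $G$ \emph{locally zero} if its sheafification is zero.

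\begin{lemma}\label{lm-loc}
If $G$ is locally zero, then $\Sing G$ is acyclic.
\end{lemma}

\begin{lemma}\label{lm-points}
Let $\Phi\to\Psi$ be a morphism of functors from algebras to abelian groups, both commuting with filtered colimits. If it is an isomorphism on all real closed valuation rings, then $\Phi(\bS(|\Delta^\bullet|))\to\Psi(\bS(|\Delta^\bullet|))$ is a quasi-isomorphism.
\end{lemma}

\begin{lemma}\label{lm-maps}
For $T\in\mathcal T$ we have $X(\bS(T))=\Map(T,X(R))$ and $X(\bS(T)[i])=\Map(T,X(\ovR))$, where $\Map$ denotes continuous semialgebraic maps.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lm-loc}]
Write $\Z[T]$ for the free abelian presheaf represented by $T$. For a cover $\mathcal U=\{T_j\to T\}$ put $G_{\mathcal U}=\coker(\bigoplus_j\Z[T_j]\to\Z[T])$. This presheaf is locally zero, and it has the \v Cech resolution
$$\dots\to\bigoplus_{j,k}\Z[T_j\times_TT_k]\to\bigoplus_j\Z[T_j]\to\Z[T].$$
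Simplices are semialgebraically connected. So $\Sing$ turns this resolution into the singular chains of the augmented \v Cech nerve of $\coprod T_j\to T$. By Proposition \ref{prop-desc} of the Appendix, $\Sing G_{\mathcal U}$ is acyclic.

Every section of a locally zero presheaf $G$ dies on some cover. So $G$ is a quotient of a direct sum of presheaves $G_{\mathcal U}$. The kernel $G'$ is again locally zero, and $H_n(\Sing G)\simeq H_{n-1}(\Sing G')$. Since negative homology vanishes, the lemma follows by induction on $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm-points}]
By Deligne's theorem \cite[VI.9.0]{SGA4}, the topos of $\mathcal T$ has enough points. A point is given by a cofiltered system $(T_\lambda)$ with the following property: for each cover of any $T_\lambda$, some transition map $T_\mu\to T_\lambda$ factors through a member of the cover. The stalk of a presheaf $G$ is $\varinjlim G(T_\lambda)$; see \cite[\S1]{GK}.

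Thus the stalk of $T\mapsto\Phi(\bS(T))$ is $\Phi(V)$, where $V=\varinjlim\bS(T_\lambda)$. By Lemma \ref{lm-loc}, applied to the kernel and cokernel, it suffices to show that $V$ is a real closed valuation ring.

The empty family covers the empty set, so every $T_\lambda$ is non-empty and $V\ne0$. Let $T=T_\lambda$ and $f,g\in\bS(T)$. We use four covers of $T$.
\begin{itemize}
\item If $fg=0$, then $\{f=0\}$ and $\{g=0\}$ cover $T$. So $V$ is a domain.
\item The subsets $\{f=sg\}$ and $\{g=sf\}$ of $T\times[-1,1]$, where $s$ is the last coordinate, cover $T$. So $V$ is a valuation ring.
\item The sets $\{f\ge0\}$ and $\{f\le0\}$ cover $T$. So $f$ or $-f$ is a square in $V$.
\item The zero set in $T\times R$ of a monic polynomial of odd degree over $\bS(T)$ is closed and bounded, and it covers $T$. So every such polynomial has a root in $V$.
\end{itemize}
Finally, $1+\sum f_j^2$ is always invertible. Hence the residue field of $V$ is formally real, and then so is the fraction field. By the last two items both fields are real closed.
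\end{proof}

\begin{proof}[Proof of Lemma \ref{lm-maps}]
Every open semialgebraic subset of $T$ has the form $\{f\ne0\}$ with $f\in\bS(T)$. By the \L ojasiewicz inequality \cite[\S2.6]{BCR}, its ring of continuous semialgebraic functions is $\bS(T)[1/f]$. Finitely many sets $\{f_j\ne0\}$ cover $T$ if and only if the $f_j$ generate the unit ideal. Principal open subsets of $\Spec\bS(T)[i]$ are also defined by real functions, since $h$ and $h\cdot\sigma(h)$ have the same zeros and so divide powers of each other. The lemma is clear for affine $X$, and by these remarks it follows in general by gluing over a finite affine cover of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-comp}]
First let $F$ have Witt-transfers. Consider the bisimplicial abelian group
$$E_{p,q}=F\bigl(\bS(|\Delta^q|)[\Delta^p]\bigr)$$
and the maps $\alpha\colon F(R[\Delta^p])\to E_{p,q}$ and $\beta\colon F(\bS(|\Delta^q|))\to E_{p,q}$. Their sources are constant in $q$ and in $p$ respectively. We claim that both maps induce quasi-isomorphisms of total complexes.

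The presheaves $h_p(A)=H_p(F(A[\Delta^\bullet]))$ have Witt-transfers and commute with filtered colimits. They are homotopy invariant by the usual prism argument. By Corollary \ref{cor-rig}, the map from the constant functor $h_p(R)$ to $h_p$ is an isomorphism on real closed valuation rings. By Lemma \ref{lm-points}, the complex $h_p(\bS(|\Delta^\bullet|))$ has homology $h_p(R)$ in degree zero and no other homology. The spectral sequence of the double complex now proves the claim for $\alpha$.

For $\beta$, fix $p$ and write $A[\Delta^p]=A[t_1,\dots,t_p]$. Put $G(T)=F(\bS(T)[t_1,\dots,t_p])$. Let $s$ be the coordinate on $[0,1]$. The substitution $t_j\mapsto st_j$ gives a natural map $G(T)\to G(T\times[0,1])$. At $s=1$ it restricts to the identity, and at $s=0$ to the projection onto $F(\bS(T))$. By the prism argument these two endomorphisms of $\Sing G$ are chain homotopic. So $\beta$ is a quasi-isomorphism for each $p$, which proves the claim.

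By the Eilenberg--Zilber theorem, $\alpha$ and $\beta$ are quasi-isomorphisms onto the diagonal $E_{\bullet,\bullet}$. Multiplication $\bS(|\Delta^p|)[\Delta^p]\to\bS(|\Delta^p|)$ gives a simplicial map $\mu\colon E_{p,p}\to F(\bS(|\Delta^p|))$ with $\mu\beta=\mathrm{id}$ and $\mu\alpha=c_F$. So $\mu$ is a quasi-isomorphism, and hence so is $c_F$.

Now let $F$ have GW-transfers and fix $n\ge1$. Run the same argument for the complex $F\xrightarrow{n}F$, taking total complexes. The presheaves $h_p$ now have GW-transfers and are killed by $n$, so Corollary \ref{cor-rig} again applies. Thus $c_F\otimes^L\Z/n$ is a quasi-isomorphism. This means that $n$ acts bijectively on the homology of the cone of $c_F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
By Theorem \ref{th-comp} it suffices to compute the homology of the complexes $\WCor(\bS(|\Delta^\bullet|),X)$ and $\GWCor(\bS(|\Delta^\bullet|),X)$. The sources of $\Theta^W$ and $\Theta$ commute with filtered colimits, because $X$ is of finite presentation. By Proposition \ref{prop-val} and Lemma \ref{lm-points} we may replace the two functors by these sources.

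By Lemma \ref{lm-maps}, the first summand of each source gives the singular chain complex of $X(R)$. For the second summand, consider the map of presheaves of sets on $\mathcal T$
$$\Map(T,X(\ovR))/\sigma\longrightarrow\Map(T,X(\ovR)/\sigma).$$
It is locally surjective: a map $T\to X(\ovR)/\sigma$ lifts on the cover $T\times_{X(\ovR)/\sigma}X(\ovR)$, which is closed and bounded by properness. It is locally injective: if $f$ and $g$ have the same image, then $\{f=g\}$ and $\{f=\sigma g\}$ cover $T$.

So the induced maps of free $\Z$-modules and of free $\Z/2$-modules have locally zero kernel and cokernel. By Lemma \ref{lm-loc} they become quasi-isomorphisms after applying $\Sing$. Hence the second summand has homology $H_*(X(\ovR)/\sigma;\Z)$ in the case of $\GWCor$, and $H_*(X(\ovR)/\sigma,X(R);\Z/2)$ in the case of $\WCor$. All the maps used are natural in $X$.
\end{proof}

\section{Appendix}

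Let $\Pic(\ovC,D)$ be the group of line bundles on $\ovC$ with a trivialisation along $D$. The first half of the following proof is the argument of \cite[\S4]{SV}.

\begin{proposition}\label{prop-pic}
In the situation of Lemma \ref{lm-curve}, condition (i) implies that the class of $a-b$ in $\Pic(\ovC,D)$ is divisible by every $m\ge1$.
\end{proposition}

\begin{proof}
Let $j\colon C\to\ovC$ be the inclusion. The Kummer sequence for the sheaf of units equal to $1$ on $D$ embeds $\Pic(\ovC,D)/m$ into $H^2_{\text{\'et}}(\ovC,j_!\mu_m)$. By proper base change, this cohomology group is unchanged by restriction to the closed fibre. So $\Pic(\ovC,D)/m$ injects into $\Pic(\ovC_\kappa,D_\kappa)/m$, and we may assume $B=\kappa$.

The degree zero part of $\Pic(\ovC,D)$ is then $J(\kappa)$, where $J$ is the generalised Jacobian, and $x\mapsto x-b$ is a morphism $C\to J$ \cite[Chapter V]{Se}. By (i), the class $a-b$ lies in the semialgebraic component of zero in $J(\kappa)$. Multiplication by $m$ on $J$ is \'etale, so $mJ(\kappa)$ is an open semialgebraic subgroup. It is therefore also closed, and it contains that component.
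\end{proof}

\begin{proposition}\label{prop-desc}
Let $p\colon T'\to T$ be a surjection in $\mathcal T$. Let $T^{(j)}$ be the $j$-fold fibre power of $T'$ over $T$, with $T^{(0)}=T$. Then the total complex of
$$\dots\to C_*(T^{(2)})\to C_*(T^{(1)})\to C_*(T^{(0)})$$
is acyclic, where $C_*$ denotes semialgebraic singular chains.
\end{proposition}

\begin{proof}
For $S\to T$ in $\mathcal T$, let $K(S)$ be the corresponding total complex for $T'\times_TS\to S$. It is acyclic if this map has a section. We use induction on $\dim T$, the case $T=\emptyset$ being trivial.

By semialgebraic choice, $p$ has a continuous semialgebraic section over $T- Z$ for some closed $Z$ with $\dim Z<\dim T$. Let $S\subset T'$ be the closure of the image of this section, and let $S_Z\subset S$ be the preimage of $Z$. The map $(S,S_Z)\to(T,Z)$ is a relative homeomorphism of closed bounded pairs, and so is its base change to each $T^{(j)}$. Such maps are isomorphisms on homology, since the homology of a closed bounded pair is the Borel--Moore homology of the difference \cite[\S11.7]{BCR}.

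Hence $K(S)/K(S_Z)\to K(T)/K(Z)$ is a quasi-isomorphism. The complexes $K(S)$ and $K(S_Z)$ are acyclic because the inclusion $S\subset T'$ provides sections. The complex $K(Z)$ is acyclic by induction. So $K(T)$ is acyclic.
\end{proof}

\end{document}
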